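# Stable Non-Ergodicity of Volume-Preserving Maps in Dimension-Free Regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** KAM theory gives volume-preserving maps which remain non-ergodic under perturbation, provided the perturbation is small in a number of derivatives that grows with the dimension. We show that, in every dimension at least three and for every $\alpha>0$, there are $C^1$ maps for which smallness in $C^{1+\alpha}$ is enough, a threshold which cannot be lowered.

## 1 Introduction

Whether a small perturbation can make a conservative system ergodic depends on what is meant by small. Oxtoby and Ulam [11] proved that a generic volume-preserving homeomorphism is ergodic. The corresponding $C^1$ statement was obtained for maps of positive entropy in [2], and very recently in general in [6]. In high regularity the answer is the opposite: Cheng and Sun [4], Xia [15] and Herman [16] found invariant tori of codimension one which survive all small volume-preserving perturbations.

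Invariant tori are obtained by solving small divisor problems, and the number of derivatives this requires grows with the dimension $d$. This leaves a widening gap. How smooth must the perturbations be for non-ergodicity to persist, and must this smoothness grow with $d$? To our knowledge, no bound independent of $d$ was available, for any unperturbed map.

In this paper (Section 2) we show that the threshold is $1$ in every dimension $d\ge3$. For each $r>1$ there is a volume-preserving diffeomorphism $f$ such that $h\circ f$ is non-ergodic for every volume-preserving $h$ that is $C^r$-close to the identity. The map $f$ can be made as smooth as we like, at the cost of a larger $r$ which is still independent of $d$. It is always less smooth than the perturbations, so we do not obtain an open set of non-ergodic $C^r$ maps. We do deduce (Section 3) that ergodicity is not prevalent among volume-preserving diffeomorphisms with Hölder continuous derivative.

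No invariant tori are involved. The map $f$ carries small balls around closed circuits and turns them as they go, so that the displacements caused by $h$ cancel. Cancelling an unknown error by rotating the frame is the principle of dynamical decoupling in quantum control, and Section 2.1 adapts its Eulerian [14] and concatenated [9] forms. We combine it with classical averaging over fast phases [10] and with nested periodic structures in the manner of Anosov and Katok [1]. Robust vanishing of all Lyapunov exponents was obtained in [3] for iterated function systems. Here it occurs for a single map, on a set of almost full volume.

## 2 Stable Non-Ergodicity under Hölder Perturbations

Let $M$ be a closed connected manifold of dimension $d$ with a smooth volume $\mu$ of total mass one. For real $t\ge1$, let $\mathrm{Diff}^t_\mu(M)$ be the group of volume-preserving diffeomorphisms of Hölder class $C^t$.

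**Theorem 1.** *For every $s>1$ there is $r=r(s)$, depending only on $s$ and satisfying $r(s)\to1$ as $s\to1$, with the following property. Let $d\ge\max(3,2\lfloor s\rfloor)$ and $\varepsilon>0$. There are $f\in\mathrm{Diff}^s_\mu(M)$, within $\varepsilon$ of the identity in $C^s$, and a neighbourhood $\mathcal U$ of the identity in $\mathrm{Diff}^r_\mu(M)$, such that for every $h\in\mathcal U$ the map $g=h\circ f$ has an invariant Cantor set $\Lambda_h$ with $\mu(\Lambda_h)>1-\varepsilon$. Moreover:*

1. *$\Lambda_h$ is a disjoint union of minimal sets of zero volume, on each of which $g$ is an odometer. In particular $g$ is not ergodic.*
2. *$g|_{\Lambda_h}$ is conjugate to $f|_{\Lambda_{\mathrm{id}}}$ by a volume-preserving homeomorphism.*
3. *The derivatives $Dg^j(x)$ are bounded uniformly in $x\in\Lambda_h$ and $j\in\mathbb Z$. In particular all Lyapunov exponents vanish on $\Lambda_h$.*

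The conclusion fails for $r=1$, because ergodic maps are dense in $\mathrm{Diff}^1_\mu(M)$ [6]. We use that result only for this remark.

To specify $r(s)$, put $\sigma=s-1$ and $n=\lfloor s\rfloor$. Choose $b>0$ and $c$, and define $\beta$ and $\gamma$, by
$$
c>\max\Big(2\sigma,\frac{\sigma}{n-\sigma}\Big),\qquad \beta=b+c+bc,\qquad \gamma=(1+b)(n+1)c. \tag{1}
$$
Then choose $\kappa$ and $r$ with
$$
\kappa>b+\gamma,\qquad b(r-1)>\gamma+\beta\kappa . \tag{2}
$$
These inequalities are strict and do not involve $d$. By increasing $s$ and decreasing $r$ slightly we may assume that neither is an integer. We put $m=\lfloor r\rfloor$ and fix an integer $p$ with
$$
(p+1)(\kappa-b-\gamma)>(1+\beta)\kappa. \tag{3}
$$
Constants $C$ may depend on $M$ and on all these choices.

### 2.1 Cancelling small errors

Let $\mathbb B$ be the closed unit ball of $\mathbb R^d$, and let $\mathcal V_k$ be the space of divergence-free polynomial vector fields of degree at most $k$. We write $\exp w$ for the time-one map of $w$, and $H^*w=(DH)^{-1}\,w\circ H$ for its pull-back by $H$.

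The first ingredient is a slow closed path of rotations which cancels every such field to order $p$, even if the field depends on rapidly turning phases.

**Proposition 2.** *Let $d\ge3$. There are positive integers $N,K$ and a smooth $N$-periodic map $U:\mathbb R\to SO(d)$ with $U(0)=I$ and the following property. For a large multiple $Q$ of $N$ put*
$$
P=Q^2,\qquad q=P^n,\qquad \alpha_i=\frac{K^i}{Q}+\frac1{P^i}\ \ (1\le i\le n),\qquad U_j=U(jN/q). \tag{4}
$$
*Let $V:\mathbb R^n/\mathbb Z^n\to\mathcal V_m$ be a trigonometric polynomial of degree at most $m+1$ in each variable, with $\sup\|V\|\le\omega$ and $q\omega$ sufficiently small. Put $w_j=U_j^*V(j\alpha)$. Then for all $k$ and $J$,*
$$
\|\exp w_q\circ\dots\circ\exp w_1-\mathrm{id}\|_{C^k(2\mathbb B)}\le C_{k,J}\big((q\omega)^{p+1}+Q^{-J}\big).
$$

The proof is given in the supplement, Section S1.

### 2.2 Cells and pulses

We construct $f$ from a tree of closed Euclidean balls, called *cells*, of radius at most a small constant $L_0$. For a cell $D$ of radius $L$ put $\eta=1/\log(1/L)$. We write $tD$ for the concentric ball scaled by $t$. All terms $o(1)$ tend to zero with $L_0$, uniformly over the cells.

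We use two elementary tools. The first is proved in Section S3.

**Lemma 3.** *Let $\Omega\subset\mathbb R^d$ be a compact convex set containing a ball of radius $w$, let $\eta$ be small, and let $0<\varrho\le\eta w$. The interior of $\Omega$ contains finitely many disjoint closed balls, with radii in $[\varrho e^{-C\log^2\eta},\varrho]$, which cover a proportion at least $1-C\eta$ of $\Omega$.*

With our choice of $\eta$, these radii are $\varrho L^{o(1)}$.

The second tool is the *twist* of a ball of centre $z$ and radius $\varrho$ by a skew-symmetric matrix $Y$ with $\|Y\|\le1$:
$$
x\mapsto z+e^{\chi(|x-z|/\varrho)Y}(x-z).
$$
Here $\chi$ is smooth, equals $1$ on $[0,1-\eta]$, vanishes on $[1-\eta/2,\infty)$, and has $k$-th derivative $O(\eta^{-k})$. A twist rotates each sphere about $z$, so it preserves volume. It is the rigid rotation $e^Y$ on the ball of radius $(1-\eta)\varrho$. Its $C^s$ distance from the identity is at most $C\|Y\|\eta^{-s-1}\varrho^{-\sigma}$.

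The cells are defined as follows.

**(0) Roots.** Fix finitely many charts in which $\mu$ is Lebesgue measure. In them choose finitely many disjoint balls of radius at most $L_0$ and total volume greater than $1-\varepsilon/2$. These are the cells of generation zero.

**(1) Containers.** Given a cell $D$ of radius $L$, pack $(1-\eta)D$ by Lemma 3 with $\varrho=L^{1+b}$. Call the resulting balls *containers*. Let $Q$ be the least multiple of $N$ exceeding $L^{-(1+b)c/2}$, and define $P,q,\alpha,U_j$ by (4).

**(2) Circuits.** Take coordinates centred at a container $B$ of radius $R$. Since $d\ge2n$, we may let $S_\vartheta$ be the rotation by the angle $2\pi\vartheta_i$ in the $i$-th coordinate plane, for $1\le i\le n$. Put $S=S_\alpha$, so that $S^q=I$.

Let $\Omega_B$ consist of the points of $(1-\eta)B$ whose polar angles in these $n$ planes all lie in $[0,2\pi/P]$. It is convex and contains a ball of radius $R/(CP)$. Pack it by Lemma 3 with $\varrho=\eta R/(CP)$. For each resulting ball $D_0$, of centre $x_0$ and radius $\ell$, put $D_j=S^jD_0$.

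**(3) Pulse.** For $0\le j<q$, twist each ball $D_j$ by the small logarithm of $S^jU_{j+1}U_j^{-1}S^{-j}$. Then twist each container by the small logarithm of $S$. The composition is the *pulse* $\phi_D$. It is supported in the interior of $D$ and satisfies
$$
\phi_D\big(S^j(x_0+\ell U_jy)\big)=S^{j+1}(x_0+\ell U_{j+1}y),\qquad |y|\le1-\eta. \tag{5}
$$

**(4) Children.** The children of $D$ are the balls $D'=(1-2\eta)D_0$.

Step (3) requires the balls $D_j$ to be disjoint. Let $0<j<q$ and write $j=P^{i-1}j'$ with $P\nmid j'$. If $i\ge2$ then $j\alpha_i\equiv j'/P \pmod 1$. If $i=1$ then $j\alpha_1=j(KQ+1)/P$, and $KQ+1$ is coprime to $P$. In both cases $j\alpha_i$ is a nonzero multiple of $1/P$ modulo one. Hence the $q$ sets $S^j\Omega_B$ have disjoint interiors.

Each of these sets occupies a proportion $1/q$ of $(1-\eta)B$. Therefore
$$
\sum_{D'\text{ child of }D}q\,\mu(D')\ge(1-C\eta)\,\mu(D). \tag{6}
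$$
The sizes involved are
$$
R=L^{1+b+o(1)},\qquad \ell=L^{1+\beta+o(1)},\qquad qL/\ell=L^{-b-\gamma+o(1)}. \tag{7}
$$

The twists in step (3) have $\|Y\|=O(1/q)$ and $\|Y\|=O(1/Q)$ respectively. Their $C^s$ distances from the identity are thus at most
$$
L^{(1+b)(nc-(1+c)\sigma)+o(1)}\qquad\text{and}\qquad L^{(1+b)(c/2-\sigma)+o(1)}.
$$
Both exponents are positive by (1).

Let $\phi_{(k)}$ be the product of the pulses of generation $k$, which have disjoint supports. Cells of generation $k$ have radius at most $L_k=L_0^{(1+b)^k}$. Hence $\|\phi_{(k)}-\mathrm{id}\|_{C^s}\le CL_k^\xi$ for some $\xi>0$.

For maps near the identity and $t>1$ we have the standard inequality
$$
\|F\circ G-\mathrm{id}\|_{C^t}\le\big(1+C\|G-\mathrm{id}\|_{C^t}\big)\|F-\mathrm{id}\|_{C^t}+\|G-\mathrm{id}\|_{C^t}. \tag{8}
$$
It follows that the partial products of
$$
f=\phi_{(0)}\circ\phi_{(1)}\circ\phi_{(2)}\circ\cdots
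$$
stay within $CL_0^\xi$ of the identity in $C^s$. They converge uniformly, and so also in $C^1$. For small $L_0$ the limit $f$ belongs to $\mathrm{Diff}^s_\mu(M)$ and is within $\varepsilon$ of the identity.

### 2.3 Return maps

For a cell $D$ of centre $z$ and radius $L$, we measure errors after rescaling:
$$
\|u\|_D=\big\|y\mapsto L^{-1}u(z+Ly)\big\|_{C^r(\mathbb B)} .
$$
A volume-preserving $C^r$ map $E:D\to\mathbb R^d$ is *admissible* if $\|E-\mathrm{id}\|_D\le L^\kappa$. The next proposition says that admissibility passes from a cell to its children.

**Proposition 4.** *Let $L_0$ be sufficiently small, let $E$ be admissible on a cell $D$, and let $D'=(1-2\eta)D_0$ be a child of $D$. Then*
$$
(E\circ\phi_D)^j(D')\subset(1-\eta)D_j\qquad(0\le j\le q),
$$
*and $(E\circ\phi_D)^q$ is admissible on $D'$.*

The proof compares $E$ with the flow of a polynomial field and applies Proposition 2. It is given in Section S2.

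### 2.4 The invariant set

*Proof of Theorem 1.* Let $\mathcal U$ be the set of $h$ which are admissible on every root. There are finitely many roots, so $\mathcal U$ is a neighbourhood of the identity. Fix $h\in\mathcal U$ and put $g=h\circ f$.

For a root $D$ put $E_D=h|_D$ and $T_D=1$. For a child $D'$ of $D$ put
$$
E_{D'}=(E_D\circ\phi_D)^q|_{D'},\qquad T_{D'}=qT_D .
$$
By Proposition 4 every $E_D$ is admissible.

If $D$ has generation $k$, let $\Phi_D$ be the restriction to $D$ of $\phi_{(k)}\circ\phi_{(k+1)}\circ\cdots$. It maps $D$ onto itself. It equals $\phi_D\circ\Phi_{D'}$ on a child $D'$, and it equals $\phi_D$ outside the children. We claim that
$$
g^{T_D}=E_D\circ\Phi_D\quad\text{on }D. \tag{9}
$$
This is clear for roots. Suppose it holds for $D$. The balls $D_1,\dots,D_{q-1}$ meet no child of $D$. So Proposition 4 and induction on $i$ give, on $D'$,
$$
g^{iT_D}=(E_D\circ\phi_D)^i\circ\Phi_{D'}\qquad(1\le i\le q). \tag{10}
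$$
Taking $i=q$ proves (9) for $D'$.

*Pieces.* Call the sets $g^j(D)$, for $0\le j<T_D$, the *pieces* of $D$. By (10) the sets $g^{iT_D}(D')$, over all children $D'$ and all $0\le i<q$, are disjoint subsets of $D$. Hence the pieces of one generation are disjoint. Moreover
$$
g^j(D')\subset g^{\,j\bmod T_D}(D)\qquad(0\le j\le T_{D'}). \tag{11}
$$
Let $\Lambda_h$ be the set of points which lie in a piece of every generation. Since $g$ preserves volume, (6) gives
$$
\mu(\Lambda_h)\ge(1-\varepsilon/2)\prod_{k\ge0}\Big(1-\frac{C}{(1+b)^k\log(1/L_0)}\Big).
$$
This exceeds $1-\varepsilon$ when $L_0$ is small.

*Derivatives.* For $1\le j\le T_D$ put $\Psi_{D,j}=g^j\circ\Phi_D^{-1}$ on $D$. For a root this is $h$. If $j=iT_D+j'$ with $0\le i<q$ and $1\le j'\le T_D$, then (10) gives
$$
\Psi_{D',j}=\Psi_{D,j'}\circ\phi_D\circ(E_D\circ\phi_D)^i\quad\text{on }D'.
$$
At every point at which it is evaluated here, the derivative of $\phi_D$ is orthogonal. The derivative of $E_D$ is within $CL^\kappa$ of the identity. So passing to a child multiplies the bounds on $(D\Psi)^{\pm1}$ by at most $\exp(CqL^\kappa)$.

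By (2) and (7), $qL^\kappa$ is at most a fixed positive power of $L$, and so is summable along any branch of the tree. The maps $\Phi_D$ are uniformly $C^1$-close to the identity. Consequently
$$
\|(Dg^j(x))^{\pm1}\|\le C\qquad(x\in D,\ 0\le j\le T_D), \tag{12}
$$
with $C$ independent of $D$. In particular the pieces of generation $k$ have diameter at most $CL_k$.

*Coding.* It follows that $\Lambda_h$ is homeomorphic to the space of sequences $(D^k,j_k)_{k\ge0}$ in which

- $D^0$ is a root and $D^{k+1}$ is a child of $D^k$;
- $j_k\in\mathbb Z/T_{D^k}\mathbb Z$, and $j_{k+1}$ reduces to $j_k$ modulo $T_{D^k}$.

This space is a Cantor set. By (11), $g$ acts on it by adding one to every $j_k$. So $\Lambda_h$ is invariant, and each branch $(D^k)$ of the tree gives an odometer.

The volume of this odometer is at most $T_{D^k}\mu(D^k)$ for every $k$. This bound tends to zero, since a whole circuit lies in one container and so $q\mu(D')\le\mu(D)/2$. This proves (1).

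The part of $\Lambda_h$ in a piece of $D$ has volume
$$
\lim_{k\to\infty}\sum_{\tilde D}(T_{\tilde D}/T_D)\,\mu(\tilde D),
$$
where $\tilde D$ ranges over the descendants of $D$ of generation $k$. Neither this number nor the coding space depends on $h$. This proves (2).

Finally, let $x\in\Lambda_h$ and $j>0$. Choose $k$ with $T_{D^k}>j$, and write $x=g^{j_k}(x')$ with $x'\in D^k\cap\Lambda_h$ and $0\le j_k<T_{D^k}$. By the coding, $g^{T_{D^k}}(x')\in D^k$. So $Dg^j(x)$ and its inverse are products of at most three matrices bounded by (12). This proves (3). ∎

### 2.5 Example: two choices of exponents

For $s$ close to one take $n=1$, $c=3\sigma$ and $b=\sqrt\sigma$. Then $\gamma=O(\sigma)$, and we may take $\beta$ and $\kappa$ of order $\sqrt\sigma$. Condition (2) holds with
$$
r=1+O(\sqrt{s-1}),
$$
in every dimension $d\ge3$. This is the assertion $r(s)\to1$ of Theorem 1.

For $s=2$ take $b=1$, with $c$ slightly above $2$ and $\kappa$ slightly above $13$. Then (2) holds with $r=79$. Thus in every dimension $d\ge4$ there is a $C^2$ map whose non-ergodicity survives all $C^{79}$-small volume-preserving perturbations.

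## 3 Prevalence

A standard setting for smooth ergodic theory is the group
$$
\mathcal G=\bigcup_{t>1}\mathrm{Diff}^t_\mu(M),
$$
which we give the Borel structure of the $C^1$ topology. Following [5, 7], call a property *prevalent* in $\mathcal G$ if there is a Borel probability measure $\mathbb P$ on $\mathcal G$ such that, for every $g\in\mathcal G$, the map $h\circ g$ has the property for $\mathbb P$-almost every $h$. A related notion, in which a finitely smooth map receives random analytic perturbations, is used in [8].

KAM theory does not decide whether ergodicity is prevalent in $\mathcal G$, because $\mathbb P$ may be carried by maps of low regularity.

**Corollary 5.** *Let $d\ge3$ and $\varepsilon>0$. For every Borel probability measure $\mathbb P$ on $\mathcal G$ there is $g\in\mathcal G$ such that, with positive probability, $h\circ g$ is not ergodic and has only zero Lyapunov exponents on a set of volume greater than $1-\varepsilon$. In particular, ergodicity is not prevalent in $\mathcal G$.*

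*Proof.* For $i\ge2$ let $\mathcal K_i$ consist of those $h$ for which $h$ and $h^{-1}$ have $C^{1+1/i}$ norm at most $i$. These sets are compact in the $C^1$ topology, and their union is $\mathcal G$. Choose $i$ with $\mathbb P(\mathcal K_i)>0$, and a point $h_0$ in the support of the restriction of $\mathbb P$ to $\mathcal K_i$.

The maps $h\circ h_0^{-1}$, for $h\in\mathcal K_i$, are bounded in $C^{1+1/i}$. By interpolation they tend to the identity in $C^{1+1/(2i)}$ as $h\to h_0$ in $C^1$. Choose $s\in(1,2)$ with $r(s)\le1+1/(2i)$, and take $f$ and $\mathcal U$ from Theorem 1. Then $h\circ h_0^{-1}\in\mathcal U$ with positive probability, and $g=h_0^{-1}\circ f$ has the required property. ∎

## 4 Discussion

The smoothness that a perturbation needs in order to leave invariant sets of positive volume intact is not governed by the dimension, and any Hölder modulus for the derivative can suffice. In particular, the $C^1$-small perturbations which produce ergodicity in [6] cannot in general be replaced by compositions with maps close to the identity in any $C^{1+\alpha}$.

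Our argument does not decide whether ergodicity is generic in $\mathrm{Diff}^r_\mu(M)$ for fixed $r\ge2$ and large $d$. The pulse of a cell acts only once per return, whereas the perturbation acts at every step, and this is why we need $r>s$. The argument also does not cover surfaces or symplectic maps, since the Hamiltonian field of $|y|^2$ is unchanged by symplectic rotations and so is not cancelled by them.

# Supplement

## S1 Proof of Proposition 2

**A nilpotent group.** Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_p$, where $\mathfrak g_k$ is a copy of $\mathcal V_{km}$. The bracket of vector fields defines maps $\mathfrak g_k\times\mathfrak g_l\to\mathfrak g_{k+l}$, which we take to be zero when $k+l>p$.

The Baker–Campbell–Hausdorff formula, with signs corresponding to composition of flows, makes $\mathfrak g$ a nilpotent group $\mathfrak G$ with polynomial multiplication and neutral element $0$. Each pull-back $A^*$, for $A\in SO(d)$, is an automorphism of $\mathfrak G$.

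We use the following standard truncation of the Magnus expansion, applied to a piecewise constant time-dependent field (see [13]). Let $w_1,\dots,w_q\in\mathcal V_m=\mathfrak g_1$, with $\delta=\sum\|w_j\|$ small. Let $Z$ be the sum of the $p$ components of the product $w_q\cdots w_1$ in $\mathfrak G$. Then, uniformly in $q$,
$$
\|\exp w_q\circ\dots\circ\exp w_1-\exp Z\|_{C^k(2\mathbb B)}\le C_k\delta^{p+1}.
$$
The $l$-th component of the product is homogeneous of degree $l$ in $V$. It therefore suffices to prove that, when $\omega=1$,
$$
w_q\cdots w_1=O(Q^{-J})\quad\text{in }\mathfrak G,\ \text{for every }J. \tag{S1}
$$

**An averaging set.** For $w\in\mathcal V_{pm}$, the Haar average of $A^*w$ over $SO(d)$ is a rotation-invariant field. As $d\ge3$, it is radial. It is also divergence-free, so its flux through every sphere about the origin vanishes. Hence it is zero.

By [12], if a path-connected space carries a probability measure of full support, then the mean of an integrable continuous map to a finite-dimensional vector space equals its equally weighted average over some finite set. So there is a finite set $\nu\subset SO(d)$ with
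$$
\sum_{A\in\nu}A^*=0\quad\text{on }\mathcal V_{pm}. \tag{S2}
$$
After a right translation we may assume that $I\in\nu$.

**A cancelling word.** A *word* is a finite sequence $W=(a_1,\dots,a_N)$ of rotations. Its *frames* are $A_0=I$ and $A_i=a_i\cdots a_1$. It is *closed* if $A_N=I$. Given an element $Z_a\in\mathfrak G$ for each letter $a$, put
$$
\pi(W)=(A_{N-1}^*Z_{a_N})\cdots(A_1^*Z_{a_2})(A_0^*Z_{a_1}).
$$
We claim that there is a nonempty closed word with $\pi(W)=0$ for every choice of the $Z_a$.

Let $W_1$ be any nonempty closed word whose frames include $\nu$. Suppose that $W_k$ is closed, that its frames include $\nu$, and that the components of $\pi(W_k)$ of grade less than $k$ always vanish. For each $A\in\nu\setminus\{I\}$, insert a copy of $W_k$ into $W_k$ at one place where the frame is $A$. Call the result $W_{k+1}$. It is closed, and its frames include $\nu$.

Each insertion adds a factor $A^*\pi(W_k)$ to the product and leaves the other factors unchanged. Modulo grades greater than $k$, these new factors are central. So, modulo those grades,
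$$
\pi(W_{k+1})=\sum_{A\in\nu}A^*\pi(W_k),
$$
which is zero by (S2). Thus $W=W_{p+1}$ proves the claim.

Let $N$ be the length of $W$. For each letter $a$ choose a smooth path $u_a:[0,1]\to SO(d)$ from $I$ to $a$ which is constant near both ends. Define
$$
U(x)=u_{a_{i+1}}(x-i)\,A_i\qquad(i\le x\le i+1,\ 0\le i<N),
$$
and extend it $N$-periodically.

Put $K=2p(m+1)+2$. If $0\ne k\in\mathbb Z^n$ and every $|k_i|\le p(m+1)$, then $\sum k_iK^i$ is a bounded nonzero integer. Since $k\cdot\alpha=Q^{-1}\sum k_iK^i+O(Q^{-2})$, for large $Q$ we get
$$
|e^{2\pi\mathrm i\,k\cdot\alpha}-1|^{-1}\le CQ. \tag{S3}
$$

**Removing the phases.** Put $\tau=N/q\le NQ^{-2}$ and $w(\vartheta,x)=U(x)^*V(\vartheta)$, so that $w_j=w(j\alpha,j\tau)$. Fix a large integer $J'$. We construct $\mathfrak G$-valued functions $z(\vartheta,x)$ and $\bar w(x)$, which are $N$-periodic in $x$ and of size $O(Q^C)$, such that
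$$
z(\vartheta+\alpha,x+\tau)^{-1}\,w(\vartheta,x)\,z(\vartheta,x)=\bar w(x)+O(Q^{C-J'}). \tag{S4}
$$
In this paragraph and the next two, the exponent $C$ is independent of $J'$, although the implied constants are not.

We treat the grades $l=1,\dots,p$ in turn. Suppose that the components of grade less than $l$ have been made independent of $\vartheta$. A transformation as in (S4), with $z$ of pure grade $l$, leaves them unchanged. It adds $z(\vartheta,x)-z(\vartheta+\alpha,x+\tau)$ to the component of grade $l$.

That component is a trigonometric polynomial in $\vartheta$ of degree at most $l(m+1)$ in each variable. Let $v(x)$ be its Fourier coefficient of index $k\ne0$. Put $\lambda=e^{2\pi\mathrm i\,k\cdot\alpha}$, and let $\mathsf T$ denote translation by $\tau$ in $x$. We take the corresponding coefficient of $z$ to be
$$
\hat z=\sum_{i=0}^{J'-1}\frac{(-\lambda)^i}{(\lambda-1)^{i+1}}(\mathsf T-1)^iv ,
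$$
and its coefficient of index zero to vanish. Then
$$
(\lambda\mathsf T-1)\hat z=v-\Big(\frac{-\lambda}{\lambda-1}\Big)^{J'}(\mathsf T-1)^{J'}v .
$$

Each factor $\mathsf T-1$ contributes $O(\tau)$ at the cost of one derivative in $x$. By (S3), $\hat z$ and its derivatives are therefore $O(Q)$ times bounds on finitely many derivatives of $v$. Likewise the last term is $O(Q^{-J'})$ times such a bound. We discard this term and pass to the next grade. Since multiplication is polynomial, after $p$ steps we obtain (S4).

The construction has two further properties:

- $\bar w(x)$ depends only on the restriction of $U$ to $[x,x+pJ'\tau]$, by a rule which commutes with translations in $x$.
- Replacing $U$ by $UA$, for a constant rotation $A$, replaces $\bar w$ by $A^*\bar w$.

The paths $u_a$ are constant near their ends, and $N$ divides $q$. So for large $Q$, the ordered product of the $\bar w(j\tau)$ over $i<j\tau\le i+1$ has the form $A_i^*Z_{a_{i+1}}$, where $Z_a$ depends on the letter $a$ but not on $i$. Hence
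$$
\bar w(q\tau)\cdots\bar w(\tau)=\pi(W)=0 .
$$

Now multiply (S4) along the points $(j\alpha,j\tau)$, for $1\le j\le q$. The factors $z$ telescope, and the two outer ones agree because $q\alpha\in\mathbb Z^n$ and $q\tau=N$. As $\mathfrak G$ is nilpotent and $q=Q^{2n}$, the errors are magnified by at most a fixed power of $Q$. Thus $w_q\cdots w_1=O(Q^{C-J'})$, with $C$ independent of $J'$. Since $J'$ is arbitrary, this proves (S1). ∎

## S2 Proof of Proposition 4

Rescale $D$ to the unit ball, so that $\|E-\mathrm{id}\|_{C^r}\le L^\kappa$. Let $B$ be the container of $D_0$, and move the origin to its centre. In these coordinates $B$ has radius $\rho_1=R/L$ and $D_0$ has radius $\rho=\ell/L$. Since $\rho_1$ is much smaller than $\eta$, we have $2B\subset D$.

**Polynomial approximation.** There is $v\in\mathcal V_m$, with $\|v\|\le CL^\kappa$, such that $\exp v$ and $E$ have the same $m$-jet at the origin.

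To see this, consider the $m$-jets whose Jacobian equals one to order $m-1$. Near the identity they form a manifold with tangent space $\mathcal V_m$, because the divergence maps fields of degree at most $m$ onto polynomials of degree at most $m-1$. The $m$-jet of $\exp v$ lies in this manifold and depends on $v$ with identity differential at $v=0$. The jet of $E$ also lies in the manifold, so the inverse function theorem gives $v$.

The difference $E-\exp v$ has $C^r$ norm at most $CL^\kappa$ and vanishing $m$-jet at the origin. Therefore
$$
|D^k(E-\exp v)|\le CL^\kappa\rho_1^{\,r-k}\quad\text{on }2B\qquad(0\le k\le m). \tag{S5}
$$

**Moving coordinates.** Let $x_0$ be the centre of $D_0$, and put
$$
H_j(y)=S^j(x_0+\rho U_jy),\qquad E_j=H_j^{-1}\circ E\circ H_j,\qquad \omega=CL^\kappa/\rho .
$$
Each $H_j$ maps $3\mathbb B$ into $2B$, and $H_q=H_0$. We have $H_j^*v=U_j^*V(j\alpha)=:w_j$, where
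$$
V(\vartheta)(y)=\rho^{-1}S_\vartheta^{-1}\,v\big(S_\vartheta(x_0+\rho y)\big).
$$
This is a $\mathcal V_m$-valued trigonometric polynomial of degree at most $m+1$ in each variable, with $\sup\|V\|\le\omega$. By (7),
$$
q\omega=L^{\kappa-b-\gamma+o(1)}. \tag{S6}
$$
By (2), this is much smaller than $\eta$.

Since $\rho\le\rho_1$, the estimate (S5) and the Hölder bound on $D^m(E-\exp v)$ give
$$
E_j=\exp w_j\circ(\mathrm{id}+\zeta_j),\qquad \|\zeta_j\|_{C^r(2\mathbb B)}\le C\omega\rho_1^{\,r}. \tag{S7}
$$

**Confinement.** Each $E_j$ moves points of $2\mathbb B$ by at most $C\omega$. By (S6), a point of $(1-2\eta)\mathbb B$ therefore remains in $(1-\eta)\mathbb B$ under $E_j\circ\dots\circ E_1$, for all $j\le q$. On the latter ball (5) reads $\phi_D\circ H_j=H_{j+1}$. By induction,
$$
H_j^{-1}\circ(E\circ\phi_D)^j\circ H_0=E_j\circ\dots\circ E_1\quad\text{on }(1-2\eta)\mathbb B .
$$
This proves the first assertion.

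**The new error.** Put $F_j=\exp w_j\circ\dots\circ\exp w_1$ and $F_0=\mathrm{id}$. By (S6), these maps and their inverses are uniformly close to the identity in $C^{m+2}(2\mathbb B)$. From (S7),
$$
E_q\circ\dots\circ E_1=F_q\circ G_q\circ\dots\circ G_1,\qquad G_j=F_{j-1}^{-1}\circ(\mathrm{id}+\zeta_j)\circ F_{j-1},
$$
and $\|G_j-\mathrm{id}\|_{C^r(\frac32\mathbb B)}\le C\omega\rho_1^{\,r}$. Inequality (8) and Proposition 2 now give
$$
\|E_q\circ\dots\circ E_1-\mathrm{id}\|_{C^r(\mathbb B)}\le C_J\big(q\omega\rho_1^{\,r}+(q\omega)^{p+1}+Q^{-J}\big).
$$

The radius of $D'$ is $L'=L^{1+\beta+o(1)}$. We compare each of the three terms with $(L')^\kappa$.

- The first is $L^{\kappa+b(r-1)-\gamma+o(1)}$. By (2), its exponent exceeds $(1+\beta)\kappa$.
- The second has an exponent exceeding $(1+\beta)\kappa$ by (3) and (S6).
- The third has this property once $J$ is fixed sufficiently large.

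Rescaling $(1-2\eta)\mathbb B$ to $\mathbb B$ costs only a constant factor. So for small $L_0$ we have $\|(E\circ\phi_D)^q-\mathrm{id}\|_{D'}\le(L')^\kappa$. The map is $C^r$ and preserves volume, and so it is admissible. ∎

## S3 Proof of Lemma 3

Shrink $\Omega$ by the factor $1-\sqrt d\,\eta$ about the centre of the given ball. By convexity, every point of the shrunken set lies at distance at least $\sqrt d\,\eta w$ from the complement of $\Omega$. So the cubes of a grid of side $\varrho$ which are contained in $\Omega$ cover a proportion at least $1-C\eta$ of it.

In each cube place the concentric ball whose radius is one third of the side. Divide the cube into equal subcubes of relative side $1/\lceil\eta^{-2}\rceil$, and keep those which miss the ball. Repeat this in each kept subcube.

Each round covers a fixed proportion of the volume remaining in the cubes, and discards a proportion $O(\eta^2)$ of it. After $\lceil C\log(1/\eta)\rceil$ rounds, the proportion left uncovered is $O(\eta)$. The balls are disjoint and lie in the interior of $\Omega$, and their radii are at least $\varrho e^{-C\log^2\eta}$. ∎
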